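\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ptp}{\mathbin{\widehat\otimes_\pi}}
\newcommand{\vtp}{\mathbin{\bar\otimes}}

\title[Changes of density and approximation properties]
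{Noncommutative changes of density and extrapolation of approximation properties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L52, 46B28; Secondary 46L54, 46B70}
\keywords{Noncommutative $L_p$-spaces, change of density, approximation property,
extrapolation, free products}

\begin{document}

\begin{abstract}
In this paper, we show that Grothendieck's approximation property extrapolates
along the $L_p$-scale of an arbitrary von Neumann algebra $\M$. If $L_p(\M)$ has
this property for one exponent $1\le p\le\infty$, then $L_q(\M)$ has the metric
approximation property for every $q$ strictly between $p$ and $p'$. We also
establish the noncommutative Johnson--Jones theorem: after a two-sided change of
density, a bounded operator on $L_p(\M)$ acts on $L_q(\M)$ for all $q$ between $p$
and $2$. As a further application of the method, we prove that the weak$^*$
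operator approximation property is stable under free products with respect to
arbitrary faithful normal states.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space has the \emph{approximation property} (AP) if its identity is a
limit of finite rank operators, uniformly on compact sets. It has the \emph{metric
approximation property} (MAP) if these operators can be taken contractive. The
classical spaces $L_p(\mu)$ have the MAP, and conditional expectations onto finite
partitions serve for all exponents at once. A general operator on $L_p(\mu)$ does
not act on the other spaces of the scale. Johnson and Jones \cite{JJ} proved,
however, that it acts on $L_2$ after a suitable change of density.

For the $L_p$-spaces of a von Neumann algebra $\M$, approximation properties do
depend on $p$. Szankowski's work \cite{Sz} yields noncommutative $L_p$-spaces
without the AP for $p>80$, while $L_2(\M)$ is always a Hilbert space. Lafforgue
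and de la Salle \cite{LdlS} found, for each $p\ne2$, group von Neumann algebras
whose $L_p$-spaces fail the operator space version of the AP. This leads to the
question whether the dependence on $p$ is monotone.
\begin{enumerate}[label=(Q\arabic*)]
\item Does the AP pass from $L_p(\M)$ to $L_q(\M)$ when $q$ lies between $p$ and
$2$? In particular, does it pass from the predual $\M_*$ to every $L_q(\M)$,
$1<q<\infty$?
\end{enumerate}

Interpolation does not answer (Q1), because the finite rank maps given on
$L_p(\M)$ need not be bounded on $L_2(\M)$. For discrete groups and operator space
approximation properties, one avoids this difficulty by averaging the maps into
Fourier multipliers \cite{HK}. This is the setting in which Junge and Ruan
\cite{JR} passed from the von Neumann algebra to its $L_p$-spaces. The averaging
uses both the group and matrix amplifications. It is therefore unavailable for the
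Banach space AP, even for group algebras; see the discussion in \cite{SL3}, where
$C_r^*(SL_3(\mathbb Z))$ is shown to fail the AP.

The same lack of $L_2$-control appears in free products. The method of Ricard and
Xu \cite{RXfree} builds maps on a free product from maps on the factors, provided
that these are also bounded on the GNS spaces. It shows that free products of
hyperfinite algebras have the complete metric approximation property
\cite{RXfree,HR}. Daws, Krajczok and Voigt \cite{DKV} proved that the
Haagerup--Kraus approximation property passes to free products of discrete quantum
groups, where multipliers are again available. The corresponding property of von
Neumann algebras is the weak$^*$ operator approximation property (W$^*$OAP), which
by Kraus's theorem \cite{Kr} is equivalent to the slice map property $S_\sigma$.
\begin{enumerate}[label=(Q\arabic*),start=2]
\item Is the W$^*$OAP stable under free products of von Neumann algebras?
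\end{enumerate}
To our knowledge, neither question had been answered, even for finite von Neumann
algebras. We answer both affirmatively, with no assumption on the algebras.

\subsection{The change of density theorem}
Throughout, $L_p(\M)$ is the Haagerup $L_p$-space. A \emph{density} is an element
$d\in L_1^+(\M)$ of full support. For $\alpha>0$, put
\[
 J_\alpha x=d^\alpha x+xd^\alpha .
\]
This map sends $L_p(\M)$ into $L_q(\M)$ when $1/q=1/p+\alpha$. Two-sided changes
of density of this kind were used by Junge and Parcet \cite{JP} to study subspaces
of $L_p(\M)$. Our first result extends the theorem of Johnson and Jones.

\begin{theorem}\label{thm:density}
Let $\M$ be $\sigma$-finite, let $1\le p\le\infty$, $p\neq2$, and let $T$ be a
bounded operator on $L_p(\M)$, normal if $p=\infty$. There is a density $d$ with
the following property. For every $q\ne p$ in the closed interval with endpoints
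$p$ and $2$, there is an operator $T_q$ on $L_q(\M)$ such that
$\|T_q\|\le C_{p,q}\|T\|$ and, with $\alpha=|1/p-1/q|$,
\[
 J_\alpha T=T_qJ_\alpha\quad\text{if }p>2,
 \qquad
 TJ_\alpha=J_\alpha T_q\quad\text{if }p<2.
\]
The constant $C_{p,q}$ depends only on $p$ and $q$.
\end{theorem}

The density is produced by the iteration of \cite{JJ}, known in weighted theory as
the Rubio de Francia algorithm \cite{RdF}. For positive maps, Hong and Yin
\cite{HY} ran this iteration with operator majorants and followed it by complex
interpolation, using symmetric weights $x\mapsto d^{\alpha/2}xd^{\alpha/2}$. See
also \cite{CLR} for Schur tests for positive maps. Our proof has the same two
stages. Since $T$ is neither positive nor completely bounded, the majorants come
from the noncommutative Grothendieck inequality, and symmetric weights cannot be
used (Remark~\ref{rem:jordan}).

\subsection{The extrapolation theorem}
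Our main result answers (Q1).

\begin{theorem}\label{thm:AP}
Let $\M$ be any von Neumann algebra and let $1\le p\le\infty$. If $L_p(\M)$ has
the AP, then $L_q(\M)$ has the MAP whenever
\[
 \Big|\frac1q-\frac12\Big|<\Big|\frac1p-\frac12\Big|.
\]
In particular, if $\M_*$ has the AP, then $L_q(\M)$ has the MAP for all
$1<q<\infty$.
\end{theorem}

Thus the exponents $1<p<\infty$ for which $L_p(\M)$ has the AP form an interval
that is invariant under $p\mapsto p'$.

Theorem~\ref{thm:density} alone does not give this result. The density varies
with the operator, and when $p=1$ the approximating operators need not be
uniformly bounded. We therefore fix the density and work on the dual side. The
main new tool is the cut-off Lemma~\ref{lem:cutoff}. It turns a trace class
operator on the weighted $L_2$-space into a nuclear tensor on $L_p(\M)$, by a
multiplication which is contractive on both spaces and close to the identity.

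\subsection{Free products}
The cut-off lemma also answers (Q2).

\begin{theorem}\label{thm:free}
Let $(\M_i,\varphi_i)_{i\in I}$ be von Neumann algebras with faithful normal
states. Their free product has the W$^*$OAP if and only if every $\M_i$ has it.
\end{theorem}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} states the known results that we use.
Section~\ref{sec:density} treats weighted norms and proves
Theorem~\ref{thm:density}. Section~\ref{sec:AP} contains the cut-off lemma and the
proof of Theorem~\ref{thm:AP}. Theorem~\ref{thm:free} is proved in
Section~\ref{sec:free}, and Section~\ref{sec:open} lists two questions that our
method leaves open.

\section{Preliminaries}\label{sec:prelim}

We collect here the required facts about noncommutative integration and
approximation properties.

\subsection{Noncommutative \texorpdfstring{$L_p$}{Lp}-spaces}
We refer to \cite{Te,PX}. The spaces $L_p(\M)$ consist of measurable operators
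affiliated with the continuous core of $\M$. One has $L_\infty(\M)=\M$,
$L_1(\M)=\M_*$, and $L_p(\M)=L_{p'}(\M)^*$ for $1<p\le\infty$ under the pairing
$\langle x,y\rangle=\tr(xy)$. We often write $L_p$ for $L_p(\M)$.

Let $1\le s<\infty$, and let $0\le h\le g$ be elements of $L_s$ of full support.
Then there is a contraction $b\in\M$ with $bg^{1/2}=h^{1/2}$. Kosaki's form of the
Powers--St\o rmer inequality \cite[Appendix]{HN} gives
\begin{equation}\label{eq:PS}
 \|g^{1/2}-h^{1/2}\|_{2s}\le\|g-h\|_s^{1/2}.
\end{equation}

For $2<p\le\infty$, we always define $s$ by $1/s=1-2/p$, so that $s$ is conjugate
to $p/2$. For $h\in L_s^+$ and $x\in L_p$, set
\[
 |x|_h^2=\tr\big(h(x^*x+xx^*)\big)=\|xh^{1/2}\|_2^2+\|h^{1/2}x\|_2^2 .
\]
By H\"older's inequality, $|x|_h^2\le2\|h\|_s\|x\|_p^2$. The next lemma is the
little Grothendieck inequality. It is due to Pisier and Haagerup for $p=\infty$
and to Lust-Piquard for $p<\infty$.

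\begin{lemma}[\cite{Pi,Ha,LP,PX}]\label{lem:GT}
Let $2<p\le\infty$. There is a constant $K$, depending only on $p$, such that
every bounded linear map $v$ from $L_p$ to a Hilbert space has the following
properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For every finite family $(x_i)$ in $L_p$,
\[
 \sum_i\|vx_i\|^2\le K^2\|v\|^2\Big\|\sum_i(x_i^*x_i+x_ix_i^*)\Big\|_{p/2}.
\]
\item If $v$ is weak$^*$-continuous, which is automatic for $p<\infty$, there is
$k\in L_s^+$ with $\|k\|_s\le K^2\|v\|^2$ and $\|vx\|\le|x|_k$ for all $x\in L_p$.
\end{enumerate}
\end{lemma}

We need the following case of an interpolation theorem of Ricard and Xu.

\begin{lemma}[\cite{RXint}]\label{lem:RX}
Let $\NN$ have a faithful normal finite trace, and let $d$ be a positive
injective measurable operator. Let $L_q(d^\alpha)$ be the space of measurable $x$
for which the norm $\|d^\alpha x+xd^\alpha\|_q$ is finite. If $2<p\le\infty$,
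$0<\theta<1$ and $1/q=(1-\theta)/2+\theta/p$, then
\[
 \big(L_2(d^{1/2-1/p}),L_p(\NN)\big)_\theta=L_q(d^{1/q-1/p})
\]
with equivalent norms, for the complex method.
\end{lemma}

The equivalence constants can be chosen to depend only on $p$ and $q$. Indeed,
rescaling the trace does not affect them, so a sequence of examples with unbounded
constants could be combined by a direct sum into a single counterexample.

Haagerup's reduction theorem will allow us to dispense with the trace.

\begin{lemma}[{\cite[Sections 2 and 3]{HJX}}]\label{lem:reduction}
Let $\varphi$ be a faithful normal state on $\M$. There are a von Neumann algebra
$\RR\supset\M$, a faithful normal conditional expectation $E:\RR\to\M$, and an
increasing sequence of von Neumann subalgebras $\RR_n\subset\RR$ with
weak$^*$-dense union, such that the state $\psi=\varphi\circ E$ satisfies the
following.
\begin{enumerate}[label=\textnormal{(\roman*)}]
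\item There are $\psi$-preserving normal conditional expectations
$E_n:\RR\to\RR_n$.
\item Each $\RR_n$ has a faithful normal finite trace, with respect to which the
density of $\psi|_{\RR_n}$ is bounded and boundedly invertible.
\end{enumerate}
\end{lemma}

In this situation $L_q(\M)$ and $L_q(\RR_n)$ are subspaces of $L_q(\RR)$, and the
densities of $\varphi$, $\psi|_{\RR_n}$ and $\psi$ are identified with one element
$d$. The maps $E$ and $E_n$ extend to contractive projections on every $L_q(\RR)$.
They commute with left and right multiplication by powers of $d$, and $E_n\to\id$
strongly when $q<\infty$; see \cite[Section 2]{JX}.

\subsection{Approximation properties}
Let $X$ be a Banach space, and let $\ptp$ denote the projective tensor product. By
Grothendieck's criterion, $X$ has the AP if and only if every element of
$X^*\ptp X$ which induces the zero operator on $X$ has trace zero. The AP passes
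from $X^*$ to $X$ and to complemented subspaces. A reflexive space with the AP has
the MAP. These facts can be found in \cite[Section 1.e]{LT}.

The \emph{stable topology} on the normal completely bounded maps of $\M$ is the
weak topology defined by the functionals
\[
 T\longmapsto f\big((T\otimes\id)(a)\big),\qquad
 a\in\M\vtp B(\ell_2),\quad f\in(\M\vtp B(\ell_2))_* .
\]
Replacing $\ell_2$ by a larger Hilbert space gives the same topology. The algebra
$\M$ has the \emph{W$^*$OAP} if $\id$ lies in the stable closure of the normal
finite rank maps. Composition is separately continuous in this topology. For a net
of complete contractions, stable convergence is the same as pointwise weak$^*$
convergence, because product functionals span a dense subspace of
$(\M\vtp B(\ell_2))_*$.

\section{Weighted norms and the change of density theorem}\label{sec:density}

In this section, we first interpolate between $L_p$ and a weighted $L_2$-space,
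and then construct a weight adapted to a given operator.

\subsection{Operators compatible with a density}
Fix $2<p\le\infty$ and a density $d$, and put $h=d^{1/s}$. Define
\[
 j:L_p\longrightarrow L_2\oplus L_2,\qquad jx=(xh^{1/2},h^{1/2}x),
\]
and let $H$ be the closure of its range. Then $\|jx\|=|x|_h$. The map $j$ is
injective and weak$^*$-continuous, so $j^*(H^*)$ is a norm dense subspace of
$L_{p'}$. In particular, a bounded net in $L_p$ which converges for $|\cdot|_h$
also converges weak$^*$ to the same limit.

\begin{definition}
Let $\BB$ be the algebra of bounded operators $T$ on $L_p$ for which there is
$\widetilde T\in B(H)$ with $jT=\widetilde Tj$. We put
$\|T\|_\BB=\max\{\|T\|,\|\widetilde T\|\}$.
\end{definition}

\begin{lemma}\label{lem:dense}
Let $2\le q<p$ and $\alpha=1/q-1/p$. Then $J_\alpha:L_p\to L_q$ has dense range.
\end{lemma}

\begin{proof}
Put $a=d^\alpha$. If $y\in L_{q'}$ annihilates the range, then $ay+ya=0$. Hence
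$(a+1)y(a+1)=(a-1)y(a-1)$, that is, $y=cyc$ with $c=(a-1)(a+1)^{-1}$. Let
$e_n=1_{[1/n,n]}(a)$. Since $\|ce_n\|<1$, the right-hand side of
\[
 e_nye_n=(ce_n)^my(ce_n)^m
\]
tends to zero in measure as $m\to\infty$. Thus $e_nye_n=0$ for every $n$. As
$e_n\uparrow1$, we get $y=0$.
\end{proof}

\begin{proposition}\label{prop:interp}
Let $2\le q<p$ and $\alpha=1/q-1/p$. Every $T\in\BB$ satisfies
\begin{equation}\label{eq:interp}
 \|J_\alpha Tx\|_q\le C_{p,q}\|T\|_\BB\|J_\alpha x\|_q,\qquad x\in L_p .
\end{equation}
Consequently, there is a unique $T_q\in B(L_q)$ with $J_\alpha T=T_qJ_\alpha$. It
has norm at most $C_{p,q}\|T\|_\BB$, and it has finite rank if $T$ does.
\end{proposition}

\begin{proof}
Since $\tr(x^*h^{1/2}xh^{1/2})\ge0$ and $h^{1/2}=d^{1/2-1/p}$, we have
\begin{equation}\label{eq:two}
 |x|_h\le\|J_{1/2-1/p}\,x\|_2\le\sqrt2\,|x|_h .
\end{equation}
This proves \eqref{eq:interp} for $q=2$.

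Let $q>2$. We may assume that $\tr(d)=1$, and we apply Lemma~\ref{lem:reduction}
to the state with density $d$. The maps $E$ and $E_n$ are contractive both for
$\|\cdot\|_p$ and for $|\cdot|_h$. Hence $E_nTE$, regarded as an operator on
$L_p(\RR_n)$, has norm at most $\|T\|_\BB$ for each of these two norms. Identify
the spaces $L_r(\RR_n)$ with the tracial ones. By Lemma~\ref{lem:reduction}(ii),
the space $L_2(d^{1/2-1/p})$ over $\RR_n$ is $L_2(\RR_n)$ with an equivalent norm,
so $L_p(\RR_n)$ is dense in it. Now \eqref{eq:two} and Lemma~\ref{lem:RX} give,
for $x\in L_p(\M)$,
\[
 \|J_\alpha E_nTEE_nx\|_q\le C_{p,q}\|T\|_\BB\|J_\alpha E_nx\|_q
 \le C_{p,q}\|T\|_\BB\|J_\alpha x\|_q .
\]
The sequence $E_nTEE_nx$ is bounded in $L_p(\RR)$. It converges to $Tx$ for
$|\cdot|_h$, because $E_n\to\id$ strongly on $L_2(\RR)$. It therefore converges
weak$^*$, and its image under $J_\alpha$ converges weakly in $L_q(\RR)$. This
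proves \eqref{eq:interp}. The remaining assertions follow from
Lemma~\ref{lem:dense}.
\end{proof}

\subsection{Construction of the density}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Assume that $\|T\|=1$, and let $p>2$ first. Choose any $h_0\in L_s^+$ of full
support. Given $h_n\in L_s^+$, the map
\[
 x\longmapsto\big(T(x)h_n^{1/2},h_n^{1/2}T(x)\big)\in L_2\oplus L_2
\]
is weak$^*$-continuous and has norm at most $(2\|h_n\|_s)^{1/2}$.
Lemma~\ref{lem:GT}(ii) yields $h_{n+1}\in L_s^+$ such that
\[
 |Tx|_{h_n}\le|x|_{h_{n+1}}\quad(x\in L_p),\qquad
 \|h_{n+1}\|_s\le2K^2\|h_n\|_s .
\]
The series $h=\sum_{n\ge0}(4K^2)^{-n}h_n$ converges in $L_s$. Its sum dominates
$h_0$, so $d=h^s$ is a density. Moreover,
\[
 |Tx|_h^2\le\sum_{n\ge0}(4K^2)^{-n}|x|_{h_{n+1}}^2\le4K^2|x|_h^2 .
\]
Thus $T\in\BB$ for this density, with $\|T\|_\BB\le\max\{1,2K\}$, and
Proposition~\ref{prop:interp} applies.

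If $p<2$, apply the first case to the weak$^*$-continuous operator $T^*$ on
$L_{p'}$. For $p<q\le2$, we obtain $S\in B(L_{q'})$ with
$J_\alpha T^*=SJ_\alpha$. The adjoint of $J_\alpha:L_q\to L_p$ is
$J_\alpha:L_{p'}\to L_{q'}$. Hence $TJ_\alpha=J_\alpha S^*$, and we take
$T_q=S^*$.
\end{proof}

\begin{remark}\label{rem:jordan}
In Theorem~\ref{thm:density}, one cannot replace $J_\alpha x$ by
$d^{\theta\alpha}xd^{(1-\theta)\alpha}$ for any $0\le\theta\le1$. Let
$2\le q<p<\infty$ and $\M=L_\infty[0,1]\oplus B(\ell_2)$, and let $(r_n)$ be the
Rademacher functions. By Khintchine's inequality, the operator
\[
 T(f,x)=\Big(\sum_{n\ge2}(x_{1n}+x_{n1})r_n,\,0\Big)
\]
is bounded on $L_p(\M)$. The second component of any density is a compact
operator. Hence the weighted $L_q$-norm of the matrix unit $e_{1n}$ tends to zero
if $\theta<1$, and that of $e_{n1}$ tends to zero if $\theta>0$. Both are mapped
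to $r_n$, whose weighted norm is a positive constant.
\end{remark}

\section{A cut-off lemma and extrapolation}\label{sec:AP}

We keep the notation $p,s,d,h,j,H,\BB$ of Section~\ref{sec:density}, with an
arbitrary density $d$. The goal is to show that the AP of $L_{p'}$ can always be
realized by operators from $\BB$.

\subsection{The cut-off lemma}
In the commutative case, the element $b_\eps$ below can be taken to be the
indicator function of a sublevel set, and property (i) is then trivial. In general
(i) is a real constraint, and we obtain $b_\eps$ from the minimax theorem.

\begin{lemma}\label{lem:cutoff}
Let $(x_i)_{i\ge1}$ be a sequence in $L_p$ with
$c=\sum_i\|x_ih^{1/2}\|_2^2<\infty$. For every $\eps>0$, there is a contraction
$b=b_\eps\in\M$ such that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\|xbh^{1/2}\|_2\le\|xh^{1/2}\|_2$ for every $x\in L_p$;
\item $\|bh^{1/2}-h^{1/2}\|_{2s}\le\eps$;
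\item $\big\|\sum_{i\le N}b^*x_i^*x_ib\big\|_{p/2}\le c\,\eps^{-2}$ for every $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of contractions in $\M$ satisfying (i) and (ii). It is
convex and weak$^*$-compact, and it contains $1$. Let $\mathcal D$ be the positive
part of the unit ball of $L_s$. For fixed $N$, consider the function
\[
 \Phi_N(b,k)=\sum_{i\le N}\|x_ibk^{1/2}\|_2^2
 =\tr\Big(k\sum_{i\le N}b^*x_i^*x_ib\Big),\qquad
 (b,k)\in\mathcal K\times\mathcal D .
\]
It is convex and weak$^*$ lower semicontinuous in $b$, and affine in $k$.

Given $k\in\mathcal D$, put $g=h+\eps^2k$ and choose a contraction $b$ with
$bg^{1/2}=h^{1/2}$. Then $bgb^*=h$, so
\[
 bhb^*\le h,\qquad bkb^*\le\eps^{-2}h .
\]
The first inequality gives (i), and the second gives
$\Phi_N(b,k)\le c\,\eps^{-2}$. By \eqref{eq:PS},
\[
 \|bh^{1/2}-h^{1/2}\|_{2s}=\|b(h^{1/2}-g^{1/2})\|_{2s}\le\eps,
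\]
so $b\in\mathcal K$. Ky Fan's minimax theorem \cite{Fan} now gives
\[
 \min_{b\in\mathcal K}\sup_{k\in\mathcal D}\Phi_N(b,k)
 =\sup_{k\in\mathcal D}\min_{b\in\mathcal K}\Phi_N(b,k)\le c\,\eps^{-2}.
\]
Thus the sets $\{b\in\mathcal K:\sup_k\Phi_N(b,k)\le c\,\eps^{-2}\}$ are nonempty.
They are compact and decrease with $N$, so they have a common point $b$. Since $s$
is conjugate to $p/2$, this point satisfies (iii).
\end{proof}

\begin{lemma}\label{lem:U}
Let $b_\eps$ be as in Lemma~\ref{lem:cutoff}, and put
$U_\eps(x)=b_\eps^*xb_\eps$. Then $U_\eps$ is contractive for each of the norms
$\|x\|_p$, $\|xh^{1/2}\|_2$ and $\|h^{1/2}x\|_2$. As $\eps\to0$, we have
$b_\eps\to1$ $*$-strongly, and $|U_\eps x-x|_h\to0$ for every $x\in L_p$.
\end{lemma}

\begin{proof}
The first assertion follows from (i) and $U_\eps(x^*)=U_\eps(x)^*$. By (ii) and
H\"older's inequality, $b_\eps\xi\to\xi$ for every $\xi$ in the dense subspace
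$h^{1/2}L_p$ of $L_2$. Hence $b_\eps\to1$ strongly. Since these are contractions,
$b_\eps^*\to1$ strongly as well. Finally,
\[
 (U_\eps x-x)h^{1/2}=b_\eps^*x(b_\eps-1)h^{1/2}+(b_\eps^*-1)xh^{1/2}
 \longrightarrow0\quad\text{in }L_2,
\]
and the same holds with $x^*$ in place of $x$.
\end{proof}

\subsection{Simultaneous approximation}
The relation $jT=\widetilde Tj$ means that
$\langle Tx,j^*\eta\rangle=\langle\widetilde Tjx,\eta\rangle$ for all $x\in L_p$
and $\eta\in H^*$. Therefore $T\mapsto(T,\widetilde T)$ identifies $\BB$ with a
weak$^*$-closed subspace of
\[
 B(L_p)\oplus_\infty B(H)=\big((L_p\ptp L_{p'})\oplus_1(H\ptp H^*)\big)^* .
\]
Let $\BB_*$ be the space of weak$^*$-continuous functionals on $\BB$. It is norm
closed in $\BB^*$. Since $j(L_p)$ is dense in $H$, every $\omega\in\BB_*$ can be
written as
\begin{equation}\label{eq:omega}
 \omega(T)=\langle u,T\rangle+\sum_{i\ge1}\langle jTx_i,\eta_i\rangle,
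 \qquad \sum_i|x_i|_h^2<\infty,\quad\sum_i\|\eta_i\|^2<\infty,
\end{equation}
with $u\in L_p\ptp L_{p'}$, $x_i\in L_p$ and $\eta_i\in H^*$.

\begin{proposition}\label{prop:simult}
Suppose that $L_{p'}$ has the AP. If $\omega\in\BB_*$ vanishes on the finite rank
elements of $\BB$, then $\omega(\id)=0$.
\end{proposition}

\begin{proof}
Write $\omega$ as in \eqref{eq:omega}. Apply Lemma~\ref{lem:cutoff} to the
sequence formed by all the $x_i$ and $x_i^*$, for which $c=\sum_i|x_i|_h^2$. Fix
$\eps>0$ and put $z_i=U_\eps x_i$. We have
$z_i^*z_i\le b_\eps^*x_i^*x_ib_\eps$ and $z_iz_i^*\le b_\eps^*x_ix_i^*b_\eps$.
Hence
\[
 \Big\|\sum_{i\in F}(z_i^*z_i+z_iz_i^*)\Big\|_{p/2}\le c\,\eps^{-2}
\]
for every finite set $F$. Let $S$ be any contraction on $L_p$. By the
Cauchy--Schwarz inequality and Lemma~\ref{lem:GT}(i), applied to $jS$,
\[
 \Big|\sum_{i\in F}\langle Sz_i,j^*\eta_i\rangle\Big|
 \le K\|j\|\,c^{1/2}\eps^{-1}\Big(\sum_{i\in F}\|\eta_i\|^2\Big)^{1/2}.
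\]
The supremum of the left-hand side over $S$ is the projective norm of
$\sum_{i\in F}z_i\otimes j^*\eta_i$. Therefore the series in
\[
 w=(U_\eps\otimes\id)(u)+\sum_{i\ge1}z_i\otimes j^*\eta_i
\]
converges in $L_p\ptp L_{p'}$. By Lemma~\ref{lem:U}, $U_\eps\in\BB$, and by
construction
\begin{equation}\label{eq:w}
 \omega(TU_\eps)=\langle w,T\rangle,\qquad T\in\BB .
\end{equation}

For $y\in L_p$ and $f\in j^*(H^*)$, the rank one operator
$T=\langle\,\cdot\,,f\rangle y$ belongs to $\BB$. The hypothesis on $\omega$ and
\eqref{eq:w} show that $\langle w,T\rangle=0$. By density, this holds for every
$f\in L_{p'}$. In other words, $w\in(L_{p'})^*\ptp L_{p'}$ induces the zero
operator on $L_{p'}$. Grothendieck's criterion gives $\langle w,\id\rangle=0$, so
$\omega(U_\eps)=0$ by \eqref{eq:w}.

By Lemma~\ref{lem:U}, $\|U_\eps\|_\BB\le1$, and $U_\eps x\to x$ for $|\cdot|_h$,
hence also weak$^*$ in $L_p$. Dominated convergence in \eqref{eq:omega} yields
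$\omega(\id)=\lim_{\eps\to0}\omega(U_\eps)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AP}]
There is nothing to prove for $p=2$. Since the AP passes from a dual space to its
predual, we may rename the exponents and assume that $2<p\le\infty$ and that
$L_{p'}(\M)$ has the AP. By reflexivity, it is enough to show that $L_q(\M)$ has
the AP for $2\le q<p$.

Suppose first that $\M$ is $\sigma$-finite. Fix a density, and let
$\alpha=1/q-1/p$. For $v\in L_q\ptp L_{q'}$, define
\[
 \omega_v(T)=\langle v,T_q\rangle,\qquad T\in\BB .
\]
Proposition~\ref{prop:interp} gives $\|\omega_v\|\le C_{p,q}\|v\|$. If
$v=J_\alpha x\otimes y$ with $x\in L_p$ and $y\in L_{q'}$, then
$\omega_v(T)=\langle Tx,J_\alpha y\rangle$, so $\omega_v\in\BB_*$. These tensors
span a dense subspace by Lemma~\ref{lem:dense}. Hence $\omega_v\in\BB_*$ for every
$v$.

Now assume that $v$ induces the zero operator. Then $v$ annihilates all finite
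rank operators on $L_q$, so $\omega_v$ vanishes on the finite rank elements of
$\BB$. By Proposition~\ref{prop:simult}, the trace $\omega_v(\id)$ of $v$ is zero.
Thus $L_q(\M)$ has the AP.

For general $\M$, let $e$ run through the upward directed set of $\sigma$-finite
projections. The space $L_{p'}(e\M e)=eL_{p'}(\M)e$ is complemented in
$L_{p'}(\M)$, so it has the AP. By the first case, $eL_q(\M)e$ has the AP. The
contractive projections $x\mapsto exe$ converge strongly to the identity of
$L_q(\M)$, which therefore has the AP as well.
\end{proof}

\section{Application to free products}\label{sec:free}

We first prove a version of Proposition~\ref{prop:simult} for the W$^*$OAP. We
then apply the resulting maps to reduced words, one letter at a time.

\subsection{Approximation on the GNS space}
Let $\varphi$ be a faithful normal state on $\M$, with density $d$ and GNS vector
$\Omega=d^{1/2}\in L_2$. In this section, $\langle\cdot,\cdot\rangle$ denotes the
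inner product, linear in the first variable.

\begin{definition}
Let $\CC(\M)$ be the algebra of normal completely bounded maps $T$ on $\M$ for
which the formulas
\[
 T^c(x\Omega)=T(x)\Omega,\qquad T^r(x^*\Omega)=T(x)^*\Omega
\]
define bounded operators on $L_2$. The \emph{joint topology} on $\CC(\M)$ is that
of stable convergence of $T$ together with $\sigma$-weak convergence of $T^c$ and
$(T^r)^*$.
\end{definition}

\begin{proposition}\label{prop:joint}
If $\M$ has the W$^*$OAP, then $\id$ lies in the joint closure of the finite rank
elements of $\CC(\M)$.
\end{proposition}

\begin{proof}
Let $\omega$ be a jointly continuous linear functional which vanishes on the
finite rank elements. By the Hahn--Banach theorem, it suffices to show that
$\omega(\id)=0$. Since $\M\Omega$ is dense in $L_2$, we can write
\[
 \omega(T)=\omega_0(T)+\sum_i\langle T(x_i)\Omega,\xi_i\rangle
 +\sum_i\langle T(y_i)\eta_i,\Omega\rangle,
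\]
where $\omega_0$ is stably continuous, $x_i,y_i\in\M$, and the sequences
$(x_i\Omega)$, $(y_i^*\Omega)$, $(\xi_i)$, $(\eta_i)$ are square summable in $L_2$.

Apply Lemma~\ref{lem:cutoff}, with $p=\infty$ and $h=d$, to the sequence formed by
the $x_i$ and the $y_i^*$. Then $U_\eps\in\CC(\M)$ by Lemma~\ref{lem:U}. By
property (iii), the column and the row
\[
 a=\sum_iU_\eps(x_i)\otimes e_{i1},\qquad a'=\sum_iU_\eps(y_i)\otimes e_{1i}
\]
belong to $\M\vtp B(\ell_2)$. Put $\xi=\sum_i\xi_i\otimes e_i$ and
$\eta=\sum_i\eta_i\otimes e_i$. The functional
\[
 \omega_\eps(T)=\omega_0(TU_\eps)
 +\big\langle(T\otimes\id)(a)(\Omega\otimes e_1),\xi\big\rangle
 +\big\langle(T\otimes\id)(a')\eta,\Omega\otimes e_1\big\rangle
\]
is defined and stably continuous on all normal completely bounded maps. For
$T\in\CC(\M)$, it equals $\omega(TU_\eps)$.

If $z\in\M$ is entire for the modular group of $\varphi$, then the KMS condition
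shows that the functional $x\mapsto\varphi(xz)$ is bounded both for $\|x\Omega\|$
and for $\|x^*\Omega\|$. So the rank one maps $x\mapsto\varphi(xz)y$, $y\in\M$,
belong to $\CC(\M)$, and $\omega_\eps$ vanishes on them. The functionals
$\varphi(\,\cdot\,z)$ are norm dense in $\M_*$. Hence $\omega_\eps$ vanishes on
all normal finite rank maps, and the W$^*$OAP gives
\[
 \omega(U_\eps)=\omega_\eps(\id)=0 .
\]
Finally, Lemma~\ref{lem:U} shows that $U_\eps\to\id$ jointly. Thus
$\omega(\id)=0$.
\end{proof}

\subsection{Reduced words}
Let $(\M,\varphi)$ be the free product of the $(\M_i,\varphi_i)$. Put
$\M_i^\circ=\ker\varphi_i$. Write the GNS space of $\varphi_i$ as
$H_i=\mathbb C\Omega\oplus H_i^\circ$, with the same letter $\Omega$ for all the
cyclic vectors. A \emph{type} is a tuple $\mathbf i=(i_1,\dots,i_n)$ in which
consecutive indices are different. A \emph{word} of type $\mathbf i$ and length
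$n$ is a product $x_1\cdots x_n$ with $x_m\in\M_{i_m}^\circ$. The words and $1$
span a weak$^*$-dense subalgebra of $\M$, which acts on the Fock space
\[
 \FF=\mathbb C\Omega\oplus\bigoplus_{\mathbf i}
 H_{i_1}^\circ\otimes\cdots\otimes H_{i_n}^\circ .
\]

\begin{lemma}[{\cite[Section 3]{RXfree}}]\label{lem:length}
The projection $P_n$ onto the words of length $n$ extends to a normal map on $\M$
with $\|P_n\|_{cb}\le\max\{1,4n\}$, where $P_0=\varphi(\cdot)1$. For $0<t<1$, the
map $\sum_{n\ge0}t^nP_n$ is unital and completely positive. It tends to $\id$
pointwise weak$^*$ as $t\to1$.
\end{lemma}

Fix a type $\mathbf i$ of length $n\ge1$. For $0\le k\le n$, consider the
subspaces
\[
 C_k=H_{i_1}^\circ\otimes\cdots\otimes H_{i_k}^\circ,\qquad
 D_k=H_{i_n}^\circ\otimes\cdots\otimes H_{i_{k+1}}^\circ
\]
of $\FF$, with $C_0=D_n=\mathbb C\Omega$. For a word $x=x_1\cdots x_n$ of type
$\mathbf i$, put
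\[
 c_k(x)=x_1\cdots x_k\Omega\in C_k,\qquad
 r_k(x)=x_n^*\cdots x_{k+1}^*\Omega\in D_k .
\]
We write $cr^*$ for the rank one operator $\langle\,\cdot\,,r\rangle c$, and set
\[
 V_{2k}=B(D_k,C_k)\quad(0\le k\le n),\qquad
 V_{2k-1}=B(D_k,C_{k-1})\vtp\M_{i_k}\quad(1\le k\le n).
\]
The next lemma is the decomposition behind the Khintchine inequality of Ricard and
Xu \cite[Section 2]{RXfree}. We give the argument because we need all the maps to
be normal.

\begin{lemma}\label{lem:words}
There are normal completely bounded maps $\gamma_l:\M\to V_l$ and
$\beta_l:V_l\to B(\FF)$, $0\le l\le2n$, with the following properties. Each
$\gamma_l$ vanishes on $1$ and on all words of type different from $\mathbf i$.
For a word $x$ of type $\mathbf i$,
\[
 \gamma_{2k}(x)=c_k(x)r_k(x)^*,\qquad
 \gamma_{2k-1}(x)=c_{k-1}(x)r_k(x)^*\otimes x_k,\qquad
 x=\sum_{l=0}^{2n}\beta_l\gamma_l(x).
\]
\end{lemma}

\begin{proof}
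Let $Q_i$ be the projection of $\FF$ onto the tensors which start in $H_i^\circ$.
An element $y\in\M_i^\circ$ is the sum of its creation part $Q_iyQ_i^\perp$, its
diagonal part $Q_iyQ_i$ and its annihilation part $Q_i^\perp yQ_i$. Expand a word
of length $n$ accordingly. Since $Q_iQ_{i'}=0$ for $i\ne i'$, only $2n+1$ terms
remain. Term number $2k$ consists of $k$ creations followed by $n-k$
annihilations. Term number $2k-1$ consists of $k-1$ creations, one diagonal part,
and $n-k$ annihilations.

Let $\FF_k$ be the closed span of $\Omega$ and the tensors which start neither in
$H_{i_k}^\circ$ nor in $H_{i_{k+1}}^\circ$, where undefined indices are ignored.
Let $\FF_k'=Q_{i_k}^\perp\FF$. We identify
\begin{equation}\label{eq:blocks}
 D_k\otimes H_{i_k}=D_k\oplus D_{k-1},\qquad
 C_{k-1}\otimes H_{i_k}=C_{k-1}\oplus C_k .
\end{equation}
For $z\in V_{2k-1}$, let $z^\circ$ be its block from $D_{k-1}$ to $C_k$. Define
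\begin{align*}
 \beta_{2k}(z)&=z\otimes1:D_k\otimes\FF_k\longrightarrow C_k\otimes\FF_k,\\
 \beta_{2k-1}(z)&=z^\circ\otimes1:D_{k-1}\otimes\FF_k'\longrightarrow
 C_k\otimes\FF_k',
\end{align*}
extended by zero to $\FF$. These maps are normal complete contractions. For a word
$x$ of type $\mathbf i$, the map $\beta_l$ sends the asserted value of
$\gamma_l(x)$ to term number $l$ of $x$.

Define $\gamma_{2k}(x)$ as the block of $P_n(x)$ from $D_k$ to $C_k$. Define
$\gamma_{2k-1}(x)$ as the block of $P_n(x)$ between the two spaces in
\eqref{eq:blocks}. To compute them, consider a term of a word of length $n$ with
$\delta\in\{0,1\}$ diagonal parts. If it maps a tensor of length $m$ to a nonzero
tensor of length $m'$, leaving a tail of length $t$ untouched, then
\[
 m+m'=n+\delta+2t .
\]
In all the blocks under consideration, $m+m'\le n+1$. Hence $t=0$, and at most one
term contributes. It is term $2k$ from $D_k$ to $C_k$, term $2k-2$ from $D_{k-1}$
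to $C_{k-1}$, and term $2k-1$ from $D_{k-1}$ to $C_k$. No term contributes from
$D_k$ to $C_{k-1}$. As $t=0$, a nonzero contribution forces the word to have type
$\mathbf i$. For such a word, the four blocks are those of
$c_{k-1}(x)r_k(x)^*\otimes x_k$, since $\varphi_{i_k}(x_k)=0$. This gives the
stated formulas. By normality, $\gamma_l$ maps all of $\M$ into $V_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Each $\M_i$ is the range of a normal conditional expectation on $\M$, which gives
the \emph{only if} part.

For the converse, assume first that $I$ is finite. Let $\mathcal Z$ be the stable
closure of the normal finite rank maps on $\M$. Let $\CC_i$ be the set of maps in
$\CC(\M_i)$ with range in $\M_i^\circ$. It contains the projection
$\pi_i(x)=x-\varphi_i(x)1$. Composing the net given by
Proposition~\ref{prop:joint} with $\pi_i$ on the left, we see that $\pi_i$ is a
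joint limit of finite rank elements of $\CC_i$.

Fix a type $\mathbf i$ of length $n$, and let $S_m\in\CC_{i_m}$ for $1\le m\le n$.
The operators $S_m^c$ and $S_m^r$ preserve $H_{i_m}^\circ$. Put
\[
 A_k=S_1^c\otimes\cdots\otimes S_k^c\in B(C_k),\qquad
 B_k=S_n^r\otimes\cdots\otimes S_{k+1}^r\in B(D_k).
\]
Define normal completely bounded maps $\Theta_l$ on $V_l$ by
\[
 \Theta_{2k}(z)=A_kzB_k^*,\qquad
 \Theta_{2k-1}(z)=(A_{k-1}\otimes1)\,(\id\otimes S_k)(z)\,(B_k^*\otimes1),
\]
and set
\[
 \Theta(S_1,\dots,S_n)=\sum_{l=0}^{2n}\beta_l\Theta_l\gamma_l .
\]
By Lemma~\ref{lem:words}, this normal completely bounded map sends a word
$x_1\cdots x_n$ of type $\mathbf i$ to $S_1(x_1)\cdots S_n(x_n)$. It vanishes on
$1$ and on all other words. By normality, it maps $\M$ into $\M$, and it has
finite rank when all the $S_m$ do.

In each $\Theta_l$, the variable $S_m$ occurs exactly once. It occurs through left
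multiplication by an amplification of $S_m^c$, through right multiplication by an
amplification of $(S_m^r)^*$, or as $\id\otimes S_m$. Consequently, $\Theta$ is
separately continuous from the joint topologies to the stable topology. Let finite
rank maps $S_m$ tend to $\pi_{i_m}$, one variable after another. We obtain
\[
 \Theta(\pi_{i_1},\dots,\pi_{i_n})\in\mathcal Z .
\]
The sum of these maps over the finitely many types of length $n$ is $P_n$. Thus
$P_n\in\mathcal Z$ for every $n\ge0$. By Lemma~\ref{lem:length}, the series
$\sum_nt^nP_n$ converges in the completely bounded norm, so its sum lies in
$\mathcal Z$. These sums are complete contractions which tend to $\id$ pointwise
weak$^*$. Hence $\id\in\mathcal Z$.

If $I$ is infinite, the state preserving conditional expectations onto the free
products of finite subfamilies converge stably to $\id$. Their ranges have the
W$^*$OAP by the first case, so $\M$ has it too.
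\end{proof}

\section{Open problems}\label{sec:open}

We end with two questions that our arguments do not settle.

\begin{enumerate}
\item Proposition~\ref{prop:simult} provides finite rank maps which approximate
the identity simultaneously for $2\le q\le p$. Their adjoints do so for
$p'\le q\le2$. If $\M$ has a finite trace and $L_p(\M)$ has the AP, is there a
single net of finite rank maps which approximates the identity on both $L_p(\M)$
and $L_{p'}(\M)$?

\item The element $b_\eps$ of Lemma~\ref{lem:cutoff} is found by weak$^*$
compactness, and it need not lie in a prescribed weak$^*$-dense $C^*$-subalgebra.
For which states does the reduced free product of $C^*$-algebras preserve the
operator approximation property?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{CLR} C. Coine, M. Laforge and \'E. Ricard, \emph{Schur tests and
estimates for positive semigroups on non commutative $L_p$}, arXiv:2609.09339.

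\bibitem{DKV} M. Daws, J. Krajczok and C. Voigt, \emph{The approximation property
for locally compact quantum groups}, arXiv:2305.04894.

\bibitem{Fan} K. Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A.
\textbf{39} (1953), 42--47.

\bibitem{Ha} U. Haagerup, \emph{The Grothendieck inequality for bilinear forms on
$C^*$-algebras}, Adv. Math. \textbf{56} (1985), 93--116.

\bibitem{HJX} U. Haagerup, M. Junge and Q. Xu, \emph{A reduction method for
noncommutative $L_p$-spaces and applications}, Trans. Amer. Math. Soc.
\textbf{362} (2010), 2125--2165.

\bibitem{HK} U. Haagerup and J. Kraus, \emph{Approximation properties for group
$C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc.
\textbf{344} (1994), 667--699.

\bibitem{HN} F. Hiai and Y. Nakamura, \emph{Distance between unitary orbits in von
Neumann algebras}, with an appendix by H. Kosaki, Pacific J. Math. \textbf{138}
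(1989), 259--294.

\bibitem{HY} G. Hong and P. Yin, \emph{New matrix-weighted norm inequalities and
extrapolation}, arXiv preprint, October 2026.

\bibitem{HR} C. Houdayer and \'E. Ricard, \emph{Approximation properties and
absence of Cartan subalgebra for free Araki--Woods factors}, Adv. Math.
\textbf{228} (2011), 764--802.

\bibitem{JJ} W. B. Johnson and L. Jones, \emph{Every $L_p$ operator is an $L_2$
operator}, Proc. Amer. Math. Soc. \textbf{72} (1978), 309--312.

\bibitem{JP} M. Junge and J. Parcet, \emph{Rosenthal's theorem for subspaces of
noncommutative $L_p$}, Duke Math. J. \textbf{141} (2008), 75--122.

\bibitem{JR} M. Junge and Z.-J. Ruan, \emph{Approximation properties for
noncommutative $L_p$-spaces associated with discrete groups}, Duke Math. J.
\textbf{117} (2003), 313--341.

\bibitem{JX} M. Junge and Q. Xu, \emph{Noncommutative Burkholder/Rosenthal
inequalities}, Ann. Probab. \textbf{31} (2003), 948--995.

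\bibitem{Kr} J. Kraus, \emph{The slice map problem and approximation properties},
J. Funct. Anal. \textbf{102} (1991), 116--155.

\bibitem{LdlS} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces
without the completely bounded approximation property}, Duke Math. J.
\textbf{160} (2011), 71--116.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces I},
Springer, 1977.

\bibitem{LP} F. Lust-Piquard, \emph{A Grothendieck factorization theorem on
$2$-convex Schatten spaces}, Israel J. Math. \textbf{79} (1992), 331--365.

\bibitem{Pi} G. Pisier, \emph{Grothendieck's theorem for noncommutative
$C^*$-algebras, with an appendix on Grothendieck's constants}, J. Funct. Anal.
\textbf{29} (1978), 397--415.

\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, Handbook of
the geometry of Banach spaces, Vol.~2, North-Holland, 2003, 1459--1517.

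\bibitem{RXfree} \'E. Ricard and Q. Xu, \emph{Khintchine type inequalities for
reduced free products and applications}, J. Reine Angew. Math. \textbf{599}
(2006), 27--59.

\bibitem{RXint} \'E. Ricard and Q. Xu, \emph{Complex interpolation of weighted
noncommutative $L_p$-spaces}, Houston J. Math. \textbf{37} (2011), 1165--1179.

\bibitem{RdF} J. L. Rubio de Francia, \emph{Factorization theory and $A_p$
weights}, Amer. J. Math. \textbf{106} (1984), 533--547.

\bibitem{Sz} A. Szankowski, \emph{On the uniform approximation property in Banach
spaces}, Israel J. Math. \textbf{49} (1984), 343--359.

\bibitem{Te} M. Terp, \emph{$L^p$ spaces associated with von Neumann algebras},
Notes, Copenhagen University, 1981.

\bibitem{SL3} \emph{The reduced group $C^*$-algebra of $\mathrm{SL}_3(\mathbb Z)$
does not have the approximation property}, preprint, arXiv:2612.26699.

\end{thebibliography}
\end{document}
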